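\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\wh}{\widehat}
\newcommand{\Int}{\mathrm{Int\,}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\supp}{\mathrm{supp\,}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\bi}{\mathbf{i}}
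\newcommand{\bk}{\mathbf{k}}
\newcommand{\bA}{\mathbf{A}}

\begin{document}

\title{Ergodic contactomorphisms of arbitrary closed contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 53D10; Secondary: 37C40, 37A40}

\begin{abstract}
We prove that every closed connected contact manifold admits an ergodic contactomorphism. In dimensions greater than $3$ it can be chosen arbitrarily $C^\infty$-close to the identity, and so that its lift to the symplectization is ergodic as well.
\end{abstract}
\maketitle

\section{Introduction}

A diffeomorphism of a manifold is called {\em ergodic} if each of its invariant measurable sets has zero or full Lebesgue measure. It need not preserve a volume form. Almost all orbits of an ergodic diffeomorphism are dense. Our main result is the following:

\begin{theorem}\label{thm:all}
Every closed connected co-oriented contact manifold $(M,\xi)$ of dimension $\geq 3$ admits an ergodic contactomorphism $f$. Moreover, $f$ can be chosen so that all its Cartesian powers $f\times\dots\times f$ are ergodic.
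\end{theorem}

In higher dimensions more is true.

\begin{theorem}\label{thm:high}
Suppose in addition that $\dim M\geq 5$. Then any $C^\infty$-neighborhood of the identity contains a contactomorphism whose lift to the symplectization of $(M,\xi)$ is ergodic, together with all its Cartesian powers.
\end{theorem}

Existence of ergodic transformations on arbitrary closed manifolds was established for homeomorphisms by J.~Oxtoby and S.~Ulam \cite{OU}, and for volume preserving diffeomorphisms, in a much stronger form, in \cite{Ka79,BFK,DP}. The contact examples known to us all require a special structure on $M$. They come from hyperbolic Reeb flows, such as geodesic flows (see \cite{Ka94}), or else from a contact circle action, as in the work of A.~Katok \cite{Ka73} and of L.~Hern\'andez-Corbato and F.~Presas \cite{HP}. For a general contact manifold we know of no earlier construction of a contactomorphism with even one dense orbit.

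The proof of Theorem \ref{thm:high} uses the conjugation method of D.~Anosov and A.~Katok \cite{AK}, in the Baire category form due to A.~Fathi and M.~Herman \cite{FH}. The new point is that no circle action on $M$ is needed: we create one, on a set of almost full measure, by a $C^\infty$-small perturbation at each step. The $3$-dimensional case of Theorem \ref{thm:all} is deduced from two theorems in \cite{Ka79,Ka94}. Our examples have fixed points, and we prove nothing about minimal contactomorphisms or about ergodicity of Reeb flows.

\section{Dynamics on the symplectization}\label{sec:dynamics}

In this section we fix the notation and recall two standard facts from ergodic theory. All contactomorphisms are assumed to preserve the co-orientation. The flow of a vector field $X$ is denoted by $X^s$, and $\T:=\R/\Z$. The norm $\|\cdot\|$ is always the $L^1$-norm.

\subsection{A criterion of ergodicity}
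The {\em symplectization} $SM\subset T^*M$ consists of the non-zero covectors which define $\xi$ with its co-orientation. A contactomorphism $f$ lifts to a symplectomorphism $\wh f:SM\to SM$. For a fixed $r\geq1$ we use the same symbol $\wh f$ for its $r$-th Cartesian power, which preserves the symplectic volume on $(SM)^r$. Given $u\in L^1((SM)^r)$ denote
$$A_N(f)u:=\frac1N\sum_{k=0}^{N-1}u\circ\wh f^{\,k}.$$
The group $\Cont(M)$ of contactomorphisms is completely metrizable in the $C^\infty$-topology. If $u$ is continuous and compactly supported, then $\|A_N(f)u\|$ is a continuous function of $f\in\Cont(M)$.

\begin{lemma}\label{lm:criterion}
Suppose that $\inf_N\|A_N(f)u\|=0$ for all $u$ from a dense subset of the space $\{u\in L^1((SM)^r);\ \int u=0\}$. Then $\wh f$ is ergodic on $(SM)^r$.
\end{lemma}
\begin{proof}
For an invariant set $E$ we have $\int_Eu=\int_EA_N(f)u$ for all $N$. Hence $\int_Eu=0$ for a dense set of functions with $\int u=0$, and therefore for all of them. Thus the indicator function of $E$ is constant almost everywhere.
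\end{proof}

\subsection{Averaging by linear maps}
An $r$-tuple $\bA$ of $m\times m$ matrices acts on $(\R^m)^r$ factor by factor.

\begin{lemma}\label{lm:linear}
Let $m\geq2$, $w\in L^1((\R^m)^r)$ and $\int w=0$. Then for any $\eps>0$ there is a finite set $\Lambda\subset SL(m,\R)$ such that
$$\Big\|\frac1{|\Lambda|^r}\sum_{\bA\in\Lambda^r}w\circ\bA\Big\|<\eps.$$
\end{lemma}
\begin{proof}
Let $G\subset SL(m,\R)$ be the group of upper triangular matrices, and $G_\Q\subset G$ the dense subgroup of rational ones. The group $G$ is transitive on $\{p\in\R^m;\ p_m\neq0\}$. A bounded measurable function on $(\R^m)^r$ which is invariant under $G_\Q^r$ is invariant under $G^r$ by weak-$*$ continuity, and hence is constant. By the Hahn--Banach theorem $w$ is an $L^1$-limit of finite sums of functions $v-v\circ\mathbf b$ with $v\in L^1$ and $\mathbf b\in G^r_\Q$. The average of $v-v\circ\mathbf b$ over $\Lambda^r$ has norm at most $\|v\|\,|\mathbf b\Lambda^r\,\triangle\,\Lambda^r|/|\Lambda|^r$. The countable group $G_\Q$ is solvable, hence amenable, so this bound tends to $0$ when $\Lambda$ runs through a F{\o}lner sequence.
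\end{proof}

\section{Charts of full measure}\label{sec:charts}

From now on $M$ is closed and connected, $\dim M=2n+1\geq3$, and $m:=n+1$. Euclidean spaces and spheres are endowed with their standard contact structures.

\subsection{A Darboux chart}
The next lemma is proven by a familiar engulfing argument, cf.\ \cite{CKS}.

\begin{lemma}\label{lm:Darboux}
There is a contact embedding $\R^{2n+1}\to M$ whose image has full measure.
\end{lemma}
\begin{proof}
Fix a smooth probability measure on $M$. We first show that for any connected open set $O\subset M$, any non-empty open $O'\subset O$ and any $\eps>0$ there is a contactomorphism $\psi$, compactly supported in $O$, such that $O\setminus\psi(O')$ has measure $<\eps$.

View $\R^{2n+1}$ as the Heisenberg group with the Kor\'anyi metric. Its translations and dilations are contact, and the Lebesgue measure is doubling. By Vitali's theorem all of $O$ except a set of measure $<\eps$ can be covered by finitely many disjoint closed Kor\'anyi balls, each taken in a Darboux chart inside $O$. Cutting off the contact Hamiltonians of dilations, we can contract these balls into arbitrarily small neighborhoods of their centers. Compactly supported contactomorphisms of $O$ act transitively on finite sets of a given cardinality, so the centers, and then the contracted balls, can be moved into $O'$. The inverse of the composition is the required $\psi$.

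Now start with any contact embedding $j_0:\R^{2n+1}\to M$, see \cite{CKS}, and a closed Euclidean ball $B_0$ centered at the origin. Given $j_k$ and $B_k$, apply the above statement to
$$O=M\setminus j_k(B_k),\qquad O'=j_k(\R^{2n+1}\setminus B_k),\qquad\eps=2^{-k},$$
and set $j_{k+1}:=\psi\circ j_k$. Then $j_{k+1}=j_k$ on $B_k$. Choose a concentric ball $B_{k+1}\supset2B_k$ so large that $M\setminus j_{k+1}(B_{k+1})$ has measure $<2^{-k}$. The map which equals $j_k$ on $B_k$ for every $k$ is the required embedding.
\end{proof}

\subsection{A cosphere bundle}
In the rest of this section and in Sections \ref{sec:main}--\ref{sec:rearrange} we assume that $m\geq3$. Denote
$$V:=\T^2\times\R^{m-2}.$$
Let $T_0^*V$ be the complement of the zero section in $T^*V$, and $S^*V:=T_0^*V/\R_+$.

\begin{lemma}\label{lm:cosphere}
There is a contact embedding $S^*V\to M$ whose image has full measure.
\end{lemma}
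\begin{proof}
The complement of the Hopf link in $S^3$ is diffeomorphic to $\T^2\times\R$. Hence $V$ embeds into $\R^m$, and $S^*V$ into $S^*\R^m$, as an open set of full measure.

Let $(q,p)$ be coordinates on $\R^m\times\R^m$. The radial projection is a contactomorphism between $S^{2m-1}\setminus\{p=0\}$ and the hypersurface $\{|p|=1\}$ endowed with the form $\frac12(p\,dq-q\,dp)$. On this hypersurface the substitution $x:=q-\frac12(p\cdot q)p$ is invertible, and
$$p\,dx=p\,dq-\tfrac12\,d(p\cdot q)=\tfrac12(p\,dq-q\,dp).$$
Thus $S^*\R^m$ is contactomorphic to $S^{2m-1}\setminus\{p=0\}$. The complement of a point in the sphere is contactomorphic to $\R^{2n+1}$, see \cite{Ge}. It remains to choose this point in $\{p=0\}$ and to apply Lemma \ref{lm:Darboux}.
\end{proof}

We fix such an embedding. It identifies $T_0^*V$ with an open subset of full measure in $SM$. Any diffeomorphism $g$ of $V$ has a cotangent lift $\wh g$, and hence acts on $S^*V$. The fibers of $S^*V$ are compact. Therefore, for a compactly supported $g$ this action extends by the identity to $M$, and we get a homomorphism
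$$\Phi:\Diff_c(V)\to\Cont(M).$$
It is continuous on the set of diffeomorphisms supported in any fixed compact set. The lift of $\Phi(g)$ to $SM$ coincides with $\wh g$ on $T_0^*V$.

\subsection{Admissible vector fields}
A contact vector field usually ceases to be contact when multiplied by a function. The advantage of $V$ is that vector fields on it can be slowed down and cut off at will.

\begin{definition}
A vector field on $V$ is called {\em admissible} if it has the form $\rho\,h_*Z$, where $Z$ is a non-zero constant vector field tangent to the factor $\T^2$, $h$ is any diffeomorphism of $V$, and $\rho\geq0$ is a smooth compactly supported function.
\end{definition}

The class of admissible fields is preserved by diffeomorphisms of $V$ and by multiplication by positive constants. Denote by $\cA$ the closure in $\Cont(M)$ of the set of all $\Phi(X^1)$ with admissible $X$. Taking $\rho=0$ we see that $\Id\in\cA$. Hence Theorem \ref{thm:high} follows from

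\begin{theorem}\label{thm:precise}
For all $f$ from a dense $G_\delta$-subset of $\cA$ the lift $\wh f$ is ergodic on $(SM)^r$ for every $r\geq1$.
\end{theorem}

\section{Construction of perturbations}\label{sec:main}

\subsection{Main proposition}
Lemma \ref{lm:criterion} and Baire's theorem reduce Theorem \ref{thm:precise} to a statement about a single function.

\begin{prop}\label{prop:main}
Let $u$ be a continuous compactly supported function on $(T_0^*V)^r$ with $\int u=0$, and let $\eps>0$. Then the set
$$\cA(u,\eps):=\{f\in\cA;\ \|A_N(f)u\|<\eps\ \text{for some }N\}$$
is dense in $\cA$.
\end{prop}

\subsection{Plan of the proof}
We say that an admissible field $Y$ is {\em periodic} on an open set $P\subset V$ if there are a connected manifold $D$, a positive integer $q$ and a diffeomorphism $P\cong D\times\R/q\Z$ which takes $Y$ to the field $\frac\p{\p t}$, $t\in\R/q\Z$.

In Section \ref{sec:periodic} we show that any admissible field $X=\rho\,h_*Z$ can be made periodic on an arbitrarily large set. To do this we tilt $h_*Z$ slightly, so that all its trajectories become closed and visit the complement of $\supp\rho$. There a $C^\infty$-small change of $\rho$ has a very large effect on the time of travel. We use this to install a {\em delay plug}, which equalizes the periods.

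Once the field is periodic, its time one map commutes with many diffeomorphisms which do not preserve the flow. In Section \ref{sec:rearrange} we find among them one which makes the average of $u$ along the conjugated flow small. The two steps are combined in Section \ref{sec:proofs}.

\section{Making the flow periodic}\label{sec:periodic}

In this section we prove

\begin{prop}\label{prop:periodic}
Let $X$ be an admissible field and $K\subset V$ a compact set. Then $\Phi(X^1)$ is a limit of contactomorphisms $\Phi(Y^1)$, where each $Y$ is admissible and periodic on an open set containing $K$.
\end{prop}

By {\em approximation} of functions and vector fields on $V$ we mean $C^\infty$-approximation with supports in a fixed compact set. The map $X\mapsto\Phi(X^1)$ is continuous in this sense.

\subsection{Leading trajectories out of the support}
Denote $B:=\T\times\R^{m-2}$.

\begin{lemma}\label{lm:tilt}
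Any admissible field can be approximated by fields which, for some diffeomorphism $V\cong B\times\T$, have the form $\rho\frac\p{\p t}$, $t\in\T$, where $\rho\geq0$ is compactly supported and no circle $b\times\T$ is contained in $\supp\rho$.
\end{lemma}
\begin{proof}
Let $X=\rho\,h_*Z$. After a perturbation we can assume that $Z$ has rational slope. Composing $h$ with a linear automorphism of $\T^2$ and rescaling $\rho$, we get global coordinates $(\theta_1,\theta_2,y)\in\T^2\times\R^{m-2}$ in which $X=\rho\frac\p{\p\theta_1}$. Choose $R$ with $\supp\rho\subset\{|y_1|<R\}$ and replace the coordinate $y_1$ by
$$y_1':=y_1-R\cos2\pi\theta_2.$$
This does not change the field $\frac\p{\p\theta_1}$. In the new coordinates set $Z_l:=l\frac\p{\p\theta_1}+\frac\p{\p\theta_2}$ for a positive integer $l$. Then $\frac\rho l Z_l\to X$ as $l\to\infty$. The vector $(l,1)$ is primitive, so $Z_l=\frac\p{\p t}$ for a suitable splitting $V\cong B\times\T$. Along a trajectory of $Z_l$ the coordinate $y_1'$ is constant, while $\theta_2$ takes all values. Hence $y_1$ varies by $2R$, and the trajectory is not contained in $\supp\rho$.
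\end{proof}

\subsection{Delay plugs}

\begin{lemma}\label{lm:delay}
Let $\rho\geq0$ be a smooth compactly supported function on $B\times\T$ such that no circle $b\times\T$ is contained in $\supp\rho$. Let $D\subset B$ be a relatively compact open set. Then $\rho$ can be approximated by functions $\rho'\geq0$ which are positive on $D\times\T$ and for which
$$\int_\T\frac{dt}{\rho'(b,t)},\qquad b\in D,$$
is an integer independent of $b$.
\end{lemma}
\begin{proof}
Choose a smooth compactly supported function $\chi:B\to[0,1]$ equal to $1$ on $D$. We will take $\rho'=\rho+\chi\sigma$ with $\sigma>0$. It suffices to make $\sigma$ arbitrarily $C^k$-small for each fixed $k\geq1$. All $C^k$-norms below are taken over $\supp\chi\times\T$, and $C$ denotes various constants which do not depend on the parameter $\delta\in(0,\frac12)$.

Set $d:=2k(k+1)$. Choose a smooth function $\gamma\geq0$ on $B\times\T$ whose zero set is exactly $\supp\rho$. By assumption $\int_\T\gamma^d\,dt$ is a positive function on $B$. Dividing $\gamma$ by the $d$-th root of this function we arrange that $\int_\T\gamma^d\,dt=1$. Denote
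$$\Pi(b):=\int_\T\frac{dt}{\rho(b,t)+\delta},\qquad q:=\lceil\delta^{-k-2}\rceil.$$
We have $\Pi\leq\delta^{-1}<q/2$ and $\|\Pi\|_{C^k}\leq C\delta^{-k-1}$. Define $\sigma$ by the equation
$$\frac1\sigma=\frac1\delta+(q-\Pi)\gamma^d.$$
At every point either $\gamma=0$ or $\rho=0$, and in both cases
$$\frac1{\rho+\sigma}=\frac1{\rho+\delta}+(q-\Pi)\gamma^d.$$
Hence the integral of $1/\rho'$ over $b\times\T$ is equal to $q$ for every $b\in D$.

It remains to estimate $\sigma$. We can write
$$\sigma=\delta\,\phi(\kappa\eta),\quad\text{where}\quad\phi(s):=\frac1{1+s^d},\quad\kappa:=(\delta q)^{1/d},\quad\eta:=\Big(1-\frac\Pi q\Big)^{1/d}\gamma.$$
The function $\phi$ and each of its derivatives are bounded on $\R$. Furthermore, $\|\eta\|_{C^k}\leq C$ and $1\leq\kappa\leq C\delta^{-(k+1)/d}$. By the chain rule
$$\|\sigma\|_{C^k}\leq C\delta\kappa^k\leq C\delta^{1-k(k+1)/d}=C\sqrt\delta,$$
which tends to $0$ with $\delta$.
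\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:periodic}]
We can assume that $X=\rho\frac\p{\p t}$ is as in Lemma \ref{lm:tilt}. Choose a connected relatively compact open set $D\subset B$ with $K\subset D\times\T$, and apply Lemma \ref{lm:delay}. The field $Y:=\rho'\frac\p{\p t}$ is admissible, and each circle $b\times\T$, $b\in D$, is its trajectory of minimal period $q$. Hence $(b,s)\mapsto Y^s(b,0)$ is the required diffeomorphism $D\times\R/q\Z\to D\times\T$.
\end{proof}

\section{Rearranging a periodic flow}\label{sec:rearrange}

Let $Y$ be periodic on $P=D\times\R/q\Z$, and denote $g:=Y^1|_P$. The map $g$ generates a free orientation preserving action of $\Z/q$ on $P$. The cotangent lift of the flow of $Y$ defines a diagonal action of the circle $\R/q\Z$ on $(T_0^*P)^r$. Denote by $\Av$ the operator of averaging over this action.

\begin{prop}\label{prop:rearrange}
For any $u\in L^1((T_0^*P)^r)$ with $\int u=0$ and any $\eps>0$ there is a compactly supported diffeomorphism $h$ of $P$ which commutes with $g$ and satisfies
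$$\|\Av(u\circ\wh h^{-1})\|<\eps.$$
\end{prop}

The diffeomorphism $h$ will be affine, in suitable coordinates, on most of the support of $u$. This way of controlling the differential of a conjugating map goes back to R.~Gunesch and A.~Katok \cite{GK}. It was also used by P.~Kunde to get ergodic projectivized derivative extensions on manifolds with a circle action.

\subsection{Moving cubes}
Let $Q:=[0,1]^m$. By a {\em cube} in $P$ we mean an orientation preserving embedding $Q\to P$, or its image.

\begin{lemma}\label{lm:disc}
Let $W\subset P$ be a finite union of disjoint cubes which are freely permuted by $\Z/q$. Then any orientation preserving embedding $e:W\to P$ commuting with $g$ extends to a compactly supported diffeomorphism of $P$ commuting with $g$.
\end{lemma}
\begin{proof}
The embedding $e$ descends to an embedding $\bar e$ of a disjoint union of cubes into the quotient $\bar P=D\times\T$. Choose one cube from each orbit and connect its center with the image of the center by a path in $P$. By general position we can assume that the projections of these paths to $\bar P$ are at distinct points at each moment. Contract the cubes in $\bar P$, move them along the projected paths, and expand them again. Since $GL_+(m,\R)$ is connected, this can be done so as to give an isotopy from the inclusion to $\bar e$. Extend it to a compactly supported diffeotopy of $\bar P$, and lift the latter to a diffeotopy of $P$ which starts at the identity. Its final map commutes with $g$ and agrees with $e$ at the chosen centers, and hence on $W$.
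\end{proof}

\begin{lemma}\label{lm:affine}
For any $A\in SL(m,\R)$ and $\delta>0$ there are a finite union $Q_A\subset\Int Q$ of disjoint closed cubes of total volume $>1-\delta$ and an embedding $T_A:Q_A\to Q$ whose differential is everywhere equal to the transpose of $A$.
\end{lemma}
\begin{proof}
Apply the transpose of $A$ to the tiling of $\R^m$ by cubes of side $1/l$. Each of the resulting tiles has volume $l^{-m}$. The number of tiles contained in $Q$ is at most $l^m$, and it is equal to $(1-o(1))l^m$ as $l\to\infty$. Assign to these tiles distinct cubes of the original tiling which lie in $Q$, map each cube to its tile by the transpose of $A$ followed by a translation, and shrink the cubes slightly.
\end{proof}

Note that the inverse of the cotangent lift of $T_A$ is given by $(T_A(x),p)\mapsto(x,Ap)$.

\subsection{Ordering cubes}
Fix a finite set $\cT$ of {\em types}. Let $\cC$ be a set of $Lq$ elements on which $\Z/q$ acts freely with generator $g$. Suppose that every element of $\cC$ is assigned a type, and that all types occur equally often. An {\em ordering} is a bijection $\Z/Lq\to\cC$, $k\mapsto C_k$, such that $C_{k+L}=gC_k$. Given an ordering, $\bk\in(\Z/Lq)^r$ and $\tau\in\cT^r$, denote by $\nu_\bk(\tau)$ the proportion of those $d\in\Z/Lq$ for which $(C_{k_1+d},\dots,C_{k_r+d})$ has type $\tau$. We call the number
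$$\frac1{(Lq)^r}\sum_{\bk}\sum_{\tau\in\cT^r}\big|\nu_\bk(\tau)-|\cT|^{-r}\big|$$
the {\em discrepancy} of the ordering.

\begin{lemma}\label{lm:order}
There is an ordering with discrepancy $O(L^{-1/2})$, where the constant depends only on $r$ and $|\cT|$.
\end{lemma}
\begin{proof}
Choose an ordering, $\bk\in(\Z/Lq)^r$ and $d,d'\in\Z/Lq$ independently and uniformly at random. With probability $1-O(1/L)$ the $2r$ indices $k_i+d$, $k_i+d'$ are pairwise distinct modulo $L$. In this case the elements of $\cC$ with these indices are uniformly distributed among the $2r$-tuples whose entries lie in distinct orbits. Such tuples form a proportion $1-O(1/L)$ of $\cC^{2r}$. Hence for every $\tau$ the expectations of $\nu_\bk(\tau)$ and $\nu_\bk(\tau)^2$ are equal to $|\cT|^{-r}+O(1/L)$ and $|\cT|^{-2r}+O(1/L)$, respectively. Thus the expectation of $(\nu_\bk(\tau)-|\cT|^{-r})^2$ is $O(1/L)$. By the Cauchy--Schwarz inequality the expected discrepancy is $O(L^{-1/2})$.
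\end{proof}

\subsection{Making the average small}

\begin{proof}[Proof of Proposition \ref{prop:rearrange}]
\noindent{\sl Part I.} The operator $u\mapsto\Av(u\circ\wh h^{-1})$ has norm $\leq1$ for every $h$. Hence it suffices to treat a dense set of functions $u$ with $\int u=0$. This allows us to assume that there are finitely many disjoint cubes $c_i:Q\to P$, $i\in I$, with the following properties:
\begin{itemize}
\item the group $\Z/q$ freely permutes the maps $c_i$;
\item $u$ vanishes unless all $r$ base points lie in $\bigcup c_i(Q)$;
\item for each $\bi\in I^r$, in the cotangent coordinates $(x,p)\in Q^r\times(\R^m)^r$ given by $c_{i_1},\dots,c_{i_r}$, the function $u$ is equal to a function $u_\bi(p)$ independent of $x$.
\end{itemize}
Indeed, take a finite family of disjoint cubes in $D\times\T$ over whose lifts to $P$ almost all of the norm of $u$ is concentrated. Subdivide the lifted cubes dyadically, and average $u$ with respect to $x$ on each product of small cubes. These averages converge in $L^1$ to the restriction of $u$. Finally, shrink the small cubes slightly to make them disjoint, and restore the condition $\int u=0$ by a small change of one of the functions $u_\bi$.

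The function $w:=\sum_\bi u_\bi$ has zero integral. Let $\Lambda$ be the set provided by Lemma \ref{lm:linear} for $w$ and $\eps/3$.

\smallskip\noindent{\sl Part II.} Let $a$ be a large multiple of $|\Lambda|$. Assign to each $j\in\{0,\dots,a-1\}^m$ a matrix $A^j\in\Lambda$, using all matrices equally often. Let $\cC$ be the set of the cubes
$$x\mapsto c_i\Big(\frac{x+j}a\Big),\qquad i\in I,\quad j\in\{0,\dots,a-1\}^m,$$
and define the type of this cube as $(i,A^j)\in\cT:=I\times\Lambda$. Then $|\cC|=|I|a^m=Lq$ for an integer $L$. In the cotangent coordinates given by $r$ cubes from $\cC$ the function $u$ has the form $u_\bi(ap)$.

Choose an ordering $k\mapsto C_k$ as in Lemma \ref{lm:order}, and let $(i(k),A(k))$ be the type of $C_k$. Note that $A(k+L)=A(k)$. Choose a cube $e_0:Q\to D\times(0,\frac1L)$ and set
$$e_k:=Y^{k/L}\circ e_0,\qquad k\in\Z/Lq.$$
These cubes are disjoint, and $e_{k+L}=g\circ e_k$. Fix $\delta>0$ with $2r\delta\|u\|<\eps/3$, and apply Lemma \ref{lm:affine} to each $A\in\Lambda$. According to Lemma \ref{lm:disc} there is a compactly supported diffeomorphism $h$ of $P$ which commutes with $g$ and satisfies
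$$h\circ C_k=e_k\circ T_{A(k)}\quad\text{on }Q_{A(k)},\qquad k\in\Z/Lq.$$

\smallskip\noindent{\sl Part III.} For $\bk\in(\Z/Lq)^r$ denote by $\bi(\bk)\in I^r$ and $\bA(\bk)\in\Lambda^r$ the tuples with entries $i(k_1),\dots,i(k_r)$ and $A(k_1),\dots,A(k_r)$. Define a function $v$ on $(T_0^*P)^r$ to be equal to
$$u_{\bi(\bk)}\big(a\bA(\bk)p\big)$$
in the cotangent coordinates given by $e_{k_1},\dots,e_{k_r}$, and to $0$ elsewhere. Then $\|v\|=\|u\|$. The functions $v$ and $u\circ\wh h^{-1}$ coincide over the products of the sets $e_k(T_{A(k)}(Q_{A(k)}))$. These products carry a proportion at least $(1-\delta)^r\geq1-r\delta$ of the norm of each of the two functions. Therefore,
\begin{equation}\label{eq:v}
\|u\circ\wh h^{-1}-v\|\leq2r\delta\|u\|<\frac\eps3.
\end{equation}

Let $\Av'$ be the average over the finite subgroup of the circle generated by $Y^{1/L}$. We have $\Av=\Av\circ\Av'$, and hence $\|\Av\,v\|\leq\|\Av'v\|$. Since $Y^{d/L}\circ e_k=e_{k+d}$, in the coordinates given by $e_{k_1},\dots,e_{k_r}$ we have
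$$\Av'v=\sum_{(\bi,\bA)\in\cT^r}\nu_\bk(\bi,\bA)\,u_\bi(a\bA p).$$
Using $a^{-mr}=|I|^r(Lq)^{-r}$ we get
$$\|\Av'v\|=\frac{|I|^r}{(Lq)^r}\sum_\bk\Big\|\sum_{(\bi,\bA)}\nu_\bk(\bi,\bA)\,u_\bi\circ\bA\Big\|.$$
Replacing here each $\nu_\bk(\bi,\bA)$ by $|\cT|^{-r}=|I|^{-r}|\Lambda|^{-r}$, and bounding the error by the discrepancy, we conclude that
$$\|\Av\,v\|\leq\Big\|\frac1{|\Lambda|^r}\sum_{\bA\in\Lambda^r}w\circ\bA\Big\|+|I|^r\max_\bi\|u_\bi\|\cdot O(L^{-1/2}).$$
The first term is $<\eps/3$ by the choice of $\Lambda$. The second is $<\eps/3$ when $a$ is large, because $I$, $\Lambda$ and the functions $u_\bi$ were chosen before $a$. Together with \eqref{eq:v} this proves the proposition.
\end{proof}

\section{The 3-dimensional case}\label{sec:3d}

For $m=2$ there is no room to tilt the trajectories as in Lemma \ref{lm:tilt}. We use instead the following two results. Let $\Delta_c\subset\C$ be the closed disc of area $c$ centered at the origin, $\Delta:=\Delta_1$, and let $\lambda$ be the rotationally invariant Liouville form $\frac12(x_1dx_2-x_2dx_1)$.

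\begin{theorem}[A. Katok, \cite{Ka79}]\label{thm:Katok}
Let $\eps_0,\eps_1,\dots$ be continuous functions on $\Delta$ which are positive on $\Int\Delta$. Then there is an area preserving Bernoulli $C^\infty$-diffeomorphism $g$ of $\Delta$, with non-zero Lyapunov exponents almost everywhere, such that for every $k$ the derivatives of order $k$ of $g-\Id$ are bounded by $\eps_k$ on some neighborhood of $\p\Delta$.
\end{theorem}

\begin{theorem}[A. Katok and K. Burns, \cite{Ka94}]\label{thm:KB}
Suppose that a smooth Reeb flow on a closed manifold has an invariant set of positive contact volume on which it is ergodic, and on which all Lyapunov exponents transverse to the flow are non-zero. Then the flow is Bernoulli on this set.
\end{theorem}

\begin{prop}\label{prop:3d}
Every closed connected contact $3$-manifold admits a contactomorphism which is weakly mixing with respect to an invariant probability measure equivalent to the Lebesgue measure.
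\end{prop}
\begin{proof}
The map
\begin{equation}\label{eq:torus}
(x,z)\mapsto e^{2\pi iz/c}\big(x,\sqrt{c/\pi-|x|^2}\,\big)
\end{equation}
identifies $(\Int\Delta_c\times\R/c\Z,\ dz+\lambda)$ with the complement of a Hopf circle in the round sphere $\{\pi|w|^2=c\}\subset\C^2$, endowed with its standard contact form. Hence by Lemma \ref{lm:Darboux} there is a contact embedding $j:\Int\Delta\times\T\to M$ whose image $\Omega$ has full measure.

Let $g$ be as in Theorem \ref{thm:Katok}, with all $\eps_k$ vanishing on $\p\Delta$. Define a function $S$ on $\Delta$ by $dS=\lambda-g^*\lambda$, $S|_{\p\Delta}=0$. The diffeomorphism
$$F(x,z):=(g(x),z+S(x))$$
of $\Delta\times\T$ preserves the form $dz+\lambda$. The function $S$ is obtained by radial integration from the boundary. Hence, choosing the $\eps_k$ radial and monotone, we can make all derivatives of $F-\Id$ decay at the boundary at any prescribed rates. On any compact subset of $\Omega$ the $C^k$-smallness of $F-\Id$ implies that $jFj^{-1}$ is $C^k$-close to the identity. Thus, viewing $M$ as a submanifold of a Euclidean space, we can arrange that for every $k$ the derivatives of order $\leq k$ of $jFj^{-1}-\Id$ are bounded near $M\setminus\Omega$ by the $k$-th power of the distance to $M\setminus\Omega$. Then $jFj^{-1}$ extends by the identity to a contactomorphism of $M$, cf.\ \cite{Ka79}. It remains to show that $F$ is weakly mixing for the product measure.

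Suppose that $F$ has a non-constant $L^2$-eigenfunction with eigenvalue $\zeta$, and expand it in a Fourier series in $z$. Each term satisfies the same equation, and the term independent of $z$ is constant, because $g$ is weakly mixing. Hence there is a non-zero function $E(x,z)=v(x)e^{2\pi ikz}$ with $k\neq0$ and $E\circ F=\zeta E$. Choose $c>\max(1,\max S)$ with $e^{2\pi ikc}=\zeta$. Extend $g$ by the identity and $S$ by $0$ to $\Delta_c$, and consider the quotient of $(\Int\Delta_c\times\R,\ dz+\lambda)$ by the map
$$(x,z)\mapsto(g(x),z+S(x)-c).$$
Over $\Int\Delta_c\setminus\Delta$ it agrees with the model \eqref{eq:torus}. Hence, adding a circle, we turn it into a closed manifold with a smooth contact form. Over $\Delta$ its Reeb flow is the special flow over $g$ with the roof function $c-S$. It is ergodic and has non-zero transverse exponents, and therefore it is Bernoulli by Theorem \ref{thm:KB}. But $E$ descends to an eigenfunction of this flow with frequency $k\neq0$, which is a contradiction.
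\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $K\subset V$ be a compact set which contains all $r$ base projections of $\supp u$. In view of Proposition \ref{prop:periodic} it suffices to approximate $\Phi(Y^1)$, where $Y$ is periodic on an open set $P\supset K$. Let $h$ be the diffeomorphism provided by Proposition \ref{prop:rearrange}, extended by the identity to $V$. The set $P$ is invariant under the flow of $Y$, and hence $h$ commutes with $Y^1$ on the whole of $V$. For $s>0$ set
$$f_s:=\Phi(h^{-1}\circ Y^s\circ h).$$
The field $s\,(h^{-1})_*Y$ is admissible, so $f_s\in\cA$. Moreover, $f_s\to\Phi(Y^1)$ as $s\to1$. If $s$ is irrational, then its multiples are equidistributed in $\R/q\Z$, and therefore
$$A_N(f_s)u\to\Av(u\circ\wh h^{-1})\circ\wh h\quad\text{in }L^1\text{ as }N\to\infty.$$
The limit has norm $<\eps$. Thus $f_s\in\cA(u,\eps)$ for all irrational $s>0$.
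\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:precise} and \ref{thm:high}]
The open set $(T_0^*V)^r$ has full measure in $(SM)^r$. Hence for each $r$ there is a countable family of functions $u$ as in Proposition \ref{prop:main} which is dense in $\{u\in L^1((SM)^r);\ \int u=0\}$. The sets $\cA(u,1/l)$, $l=1,2,\dots$, are open and dense in the completely metrizable space $\cA$. Their intersection over all $r$, $u$ and $l$ is a dense $G_\delta$-set, and by Lemma \ref{lm:criterion} its elements have the required property. As $\Id\in\cA$, this set meets every neighborhood of the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
If $\dim M\geq5$ we apply Theorem \ref{thm:high} and note that the preimage in $(SM)^r$ of an invariant subset of $M^r$ is invariant. If $\dim M=3$ we apply Proposition \ref{prop:3d}, since all Cartesian powers of a weakly mixing transformation are ergodic.
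\end{proof}

In contrast to the $3$-dimensional examples, those of Theorem \ref{thm:high} are not strict contactomorphisms even in the measurable sense.

\begin{corollary}
A contactomorphism $f$ as in Theorem \ref{thm:high} preserves no measurable $1$-form which defines $\xi$ almost everywhere, and no non-zero absolutely continuous $\sigma$-finite measure.
\end{corollary}
\begin{proof}
If $\beta$ were such a form, then $\eta\mapsto|\eta/\beta|$ would be a non-constant invariant function on $SM$. Let $\alpha$ be a smooth contact form, and suppose that a non-zero $\sigma$-finite measure $w\,\alpha\wedge(d\alpha)^n$ is invariant. Ergodicity of $f$ implies that $0<w<\infty$ almost everywhere, and then $\beta=w^{1/(n+1)}\alpha$ is an invariant form.
\end{proof}

\end{document}
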